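# Which four-dimensional TQFTs detect exotic smooth structures?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a four-dimensional oriented TQFT over a field $\Bbbk$ that distinguishes homeomorphic closed 4-manifolds exists if and only if $\Bbbk$ has positive characteristic. In characteristic zero, every four-dimensional TQFT is automatically semisimple. The obstruction disappears for $\mathbb Z/2$-graded state spaces: a single super TQFT over $\mathbb Q$ distinguishes infinitely many smooth structures on the K3 surface. In both positive cases, TQFTs determine the Seiberg–Witten function of a simply connected 4-manifold with $b^+\ge2$.

## 1. Introduction

Manifolds are smooth, compact and oriented, and homeomorphisms preserve orientation. An $n$-dimensional *TQFT* is a symmetric monoidal functor $Z$ from the full oriented bordism category to $\mathrm{Vect}_\Bbbk$. A *super TQFT* takes values in super vector spaces, as Atiyah's axioms also allow [A]. In both cases the state spaces are finite-dimensional.

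Crane and Frenkel [CF] proposed building a four-dimensional TQFT comparable to Donaldson–Floer theory from categorified quantum groups. Their sums diverged, and Crane and Yetter [CY] introduced the deformation theory of bitensor categories to look for a finite version. Behind this program is the following question, which Reutter [R] calls a major open problem in quantum topology.

> Is there a four-dimensional TQFT that distinguishes homeomorphic closed oriented 4-manifolds?

### Previous results

Unitary theories cannot distinguish homeomorphic simply connected 4-manifolds [FKN+]. The strongest negative result is Reutter's [R]. Call $Z$ *semisimple* if the algebras $Z(S^3)$ and $Z(S^1\times S^2)$ are semisimple. He proved that such theories see only stable diffeomorphism type, and that unitary and once-extended theories are semisimple. This left the non-semisimple case open, and candidates have been sought there [CGHP].

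The known positive results concern other settings. Unoriented theories and state sums distinguish some non-orientable exotic pairs, which are not stably diffeomorphic [RS, H]. Skein lasagna modules detect exotic manifolds with boundary [RW]. Neither those modules nor Floer homology give a TQFT in the above sense. The axioms are a real restriction: no seven-dimensional TQFT detects the Milnor sphere [GR].

### New results

**Theorem A.** *Over a field of characteristic zero, every four-dimensional TQFT is semisimple. Hence it takes equal values on homeomorphic closed 4-manifolds.*

For a closed connected 4-manifold $X$ with $b_1=0$ and $b^+\ge2$, let $SW(\mathfrak s)$ be the Seiberg–Witten invariant counting zero-dimensional moduli spaces. For manifolds of simple type this is the whole invariant. If $H_1(X;\mathbb Z)=0$, we regard it, via $c_1$, as a function $SW_X$ on $H^2(X;\mathbb Z)$. Let $B(X)$ be the smallest primitive sublattice containing its support.

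Let $E(2)_m$ be the multiplicity-$m$ logarithmic transform of K3. For odd $m\geq1$ it is homeomorphic to $K3=E(2)_1$.

**Theorem B.** *Let $\Bbbk$ be a field. "Theory" means a four-dimensional TQFT over $\Bbbk$ if $\operatorname{char}\Bbbk>0$, and a four-dimensional super TQFT over $\Bbbk$ if $\operatorname{char}\Bbbk=0$.*

1. *There is a theory with $Z(K3)=1$ and $Z(E(2)_3)=0$.*
2. *If $\operatorname{char}\Bbbk=0$, there is a theory with $Z(E(2)_m)=m^2$ for all odd $m\geq1$.*
3. *Let $X,X'$ be closed and connected, with $H_1(-;\mathbb Z)=0$ and $b^+\ge2$. If all theories agree on $X$ and $X'$, then some isometry $B(X)\to B(X')$ carries $SW_X$ to $\pm SW_{X'}$.*

Theorem B follows from two further results. A function on a product of two sets has *finite rank* if it is a finite sum of products of functions of one variable. Such functions form an algebra. A *filling* of a nonempty closed connected manifold $Y$ is a connected manifold with boundary identified with $Y$. A diffeomorphism invariant $f$ of closed connected $n$-manifolds has *finite rank* if, for every such $Y^{n-1}$, the function $f(X_1\cup_YX_2)$ of fillings $X_1$ of $Y$ and $X_2$ of $\overline Y$ has finite rank.

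**Theorem C.** *Let $n\ge2$, and let $f$ be a $\Bbbk$-valued invariant of closed connected $n$-manifolds that vanishes whenever $b_1>0$. Then $f$ is the partition function of a TQFT (a super TQFT, if $\operatorname{char}\Bbbk=0$) if and only if it has finite rank.*

Fix $N\ge2$ and a finite free $\mathbb Z/N$-module $H$ with a symmetric bilinear form. Let $\mathcal X(H)$ consist of the closed connected 4-manifolds with $b^+\ge2$, with $H_1(X;\mathbb Z/N)=0$, and with $H_2(X;\mathbb Z/N)$ isometric to $H$. For $X\in\mathcal X(H)$ define $sw_X\in\mathbb Z^H$ by
$$sw_X(a)=\sum_{PD(c_1(\mathfrak s))\equiv a\ (\mathrm{mod}\ N)}SW(\mathfrak s).$$
This vector is well defined up to the finite group $\mathcal G=O(H)\times\{\pm1\}$, where $-1$ changes its overall sign.

**Theorem D.** *Let $P$ be a $\mathcal G$-invariant integer polynomial on $\mathbb Z^H$. The invariant equal to $P(sw_X)$ on $\mathcal X(H)$, and to zero elsewhere, has finite rank over $\mathbb Q$.*

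Theorems A and C use no gauge theory. The theories in Theorem B take Seiberg–Witten invariants as input, so they do not give a combinatorial definition of those invariants. We make no detection claim for $b^+\le1$.

## 2. Proof of Theorem A

The idea is that the state spaces of connected sums of lens spaces obey a uniform upper bound. Failure of semisimplicity would produce a supergroup whose power maps violate this bound.

The bordism category has a countable skeleton. A TQFT in characteristic zero is therefore defined over a countable field, which embeds in $\mathbb C$. Semisimplicity is unaffected by field extension in characteristic zero, so we work over $\mathbb C$.

### 2.1. Standard facts

Let $Z$ be an $n$-dimensional TQFT, $n\ge2$. Then $Z(S^{n-1})$ is a commutative Frobenius algebra with trace $\varepsilon$. Puncturing a closed connected $n$-manifold $M$ gives an element $[M]$ of this algebra, with
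$$[M\#M']=[M][M'],\qquad Z(M)=\varepsilon[M].$$
By Sawin [S], $Z$ splits as a direct sum of TQFTs indexed by the local factors of $Z(S^{n-1})$.

The handle element $h=[S^1\times S^{n-1}]$ satisfies $\varepsilon(ha)=\operatorname{tr}(a\cdot)$, so it annihilates every nilpotent element. Thus $h$ is invertible in each local factor equal to $\mathbb C$, and $h^2=0$ in every other local factor.

Let $Z'=Z(S^1\times-)$. For a closed $(n-1)$-manifold $Y$,
$$\dim Z(Y)=Z'(Y).\tag{1}$$
This is where our hypothesis enters. In characteristic $p$ the right side gives only the dimension modulo $p$, and for super theories it gives only the superdimension.

For $n\geq3$, applying (1) to powers of the handle element of $Z'$ gives a constant $C$ with
$$\dim Z(\#^gS^1\times S^{n-2})\le C^{g+1}.\tag{2}$$

Let $R=Z'(S^{n-2})$, with trace $\varepsilon'$. An element $x\in R$ can be *inserted* along a framed circle in an $n$-manifold: delete a tubular neighborhood and feed $x$ into the new boundary. Insertions along parallel circles multiply. Inserting $x$ along $S^1\times\mathrm{pt}\subset S^1\times S^{n-1}$ gives $\varepsilon'(x)$. This holds for any framing, since framings differ by fiberwise rotations.

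### 2.2. Permutation open books

Let $n\in\{3,4\}$. Let $L$ be a closed connected $(n-1)$-manifold, and let $L^\circ$ be $L$ minus an open ball. Form $\Pi_\ell$ from $B^{n-1}$ by replacing $\ell$ small balls with copies of $L^\circ$.

For each $\sigma\in S_\ell$, choose a braid that permutes the small balls by $\sigma$, moving each by translations. It induces a diffeomorphism $\varphi_\sigma$ of $\Pi_\ell$ that fixes the boundary and permutes the copies of $L^\circ$. Let $W_\sigma$ be $\Pi_\ell\times I$ with one end parametrized by $\varphi_\sigma$. It is a filling of $\#^\ell(L\#\overline L)$.

The manifold $W_\sigma\cup\overline W_\tau$ is the open book with page $\Pi_\ell$ and monodromy $\varphi_\tau^{-1}\varphi_\sigma$. It is obtained from $S^n$ by replacing a neighborhood of each component of a closed braid with $S^1\times L^\circ$. The components correspond to the cycles of $\tau^{-1}\sigma$.

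The next lemma adapts the factorial-growth argument of Etingof and Penneys [EP].

**Lemma 1.** *Let $n\in\{3,4\}$. Suppose that $Z(S^{n-1})=\mathbb C$ and $Z(S^2\times S^{n-2})\ne0$. Then $R=Z(S^1\times S^{n-2})$ is semisimple.*

For $n=3$ the second hypothesis follows from the first by (1).

*Proof.* Suppose not. A generator $x$ of the socle of a nonreduced local factor of $R$ has $x^2=0$ and $\varepsilon'(x)\ne0$.

Take $L=S^1\times S^{n-2}$. In the middle page of $W_\sigma$, insert $x$ along the product-framed circle $S^1\times\mathrm{pt}$ in each copy of $L^\circ$. This gives a vector
$$v_\sigma\in Z(\#^{2\ell}S^1\times S^{n-2}),$$
which we pair with $Z(\overline W_\tau)$.

If $\sigma\ne\tau$, going once around the open book carries one marked circle to a different one. These two circles are parallel, so the pairing vanishes.

If $\sigma=\tau$, the open book is a connected sum of $\ell$ copies of
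$$\partial(L^\circ\times D^2)=(S^1\times S^{n-1})\#(S^{n-2}\times S^2).$$
Each copy carries $x$ along $S^1\times\mathrm{pt}$ in its first summand. Since $Z(S^{n-1})=\mathbb C$, values multiply under connected sum up to a nonzero constant. Hence the pairing is nonzero.

The $\ell!$ vectors $v_\sigma$ are therefore independent. This contradicts (2) for large $\ell$. ∎

### 2.3. A uniform upper bound

From now on $Z$ is four-dimensional. Write $L_m=L(m,1)$, so that $\overline L_m=L_{-m}$.

**Lemma 2.** *There is a constant $C_0$ such that, for all $\ell,m\geq1$,*
$$\dim Z\big(\#^\ell(L_m\#\overline L_m)\big)\le C_0^{\ell+1}.$$

*Proof.* Decompose the three-dimensional theory $Z'$ as $\bigoplus Z_i$, with each $Z_i(S^2)$ local. For connected $Y$, a cancelling pair of 1- and 2-handles shows that $Z(Y)$ is a retract of $Z(Y\#S^1\times S^2)$. Using this twice, and then (1),
$$\dim Z(Y)\le Z'\big(Y\#^2(S^1\times S^2)\big)=\sum_i\varepsilon_i([Y]_i\,h_i^2).$$
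Only summands with $Z_i(S^2)=\mathbb C$ contribute. It suffices to show that for each of them $Z_i(L_m)$ is periodic in $m\in\mathbb Z$.

By Lemma 1, the commutative algebra $Z_i(T^2)$ is semisimple. The mapping cylinder of the Dehn twist along $S^1\times\mathrm{pt}$ is obtained by surgery on that curve in $T^2\times I$. The twist therefore acts by multiplication by an element of $Z_i(T^2)$, and so is diagonalizable.

On the other hand, $Z_i(T^2)$ is a summand of $Z(T^3)$, and the twist is the restriction of the action of an elementary matrix of $SL_3(\mathbb Z)$. The matrix $E_{12}=[E_{13},E_{32}]$ commutes with $E_{13}$ and $E_{32}$. It therefore has determinant one on each of its generalized eigenspaces in $Z(T^3)$, so its eigenvalues are roots of unity.

Thus the twist has finite order on $Z_i(T^2)$. The genus-one gluing maps of the $L_m$ differ by its powers, which proves periodicity. ∎

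### 2.4. A supergroup

Fix an algebra homomorphism $\pi:Z(S^3)\to\mathbb C$. For fillings $X_1$ of $Y$ and $X_2$ of $\overline Y$, puncturing $X_2$ shows that
$$\operatorname{rank}\big(\pi[X_1\cup_YX_2]\big)_{X_1,X_2}\le\dim Z(Y).\tag{3}$$

For a finite group presentation $K$, let $N(K)$ be the spin five-dimensional handlebody with one 0-handle, a 1-handle for each generator, and a 2-handle for each relator. It is well defined up to diffeomorphism. Indeed, homotopic links in a 4-manifold are isotopic, a spin structure on the 1-handlebody fixes the framings, and all such spin structures are related by diffeomorphisms.

Put $F(K)=\pi[\partial N(K)]$. This is multiplicative under free products. By handle slides and cancellation, it is invariant under the Andrews–Curtis moves:

- inverting or conjugating a relator, or multiplying it by another relator;
- adding or deleting a generator $z$ together with a relator $zw^{-1}$, where $z$ occurs nowhere else.

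Suppose $K_1$ and $K_2$ share $g$ generators. Then $N(K_1\cup K_2)$ is obtained by gluing $N(K_1)$ and $N(K_2)$, compatibly with spin structures, along the copies of $\natural^gS^1\times B^3$ in their boundaries that represent those generators. Its boundary therefore splits along $\#^gS^1\times S^2$ into a piece depending only on $K_1$ and a piece depending only on $K_2$. By (2) and (3),
$$\operatorname{rank}\big(F(K_1\cup K_2)\big)_{K_1,K_2}\le C^{g+1}.\tag{4}$$

The next proof uses the category of 2-complexes and its Hopf algebra object [Q, B]. The passage from an exponential rank bound to Deligne's theorem follows [EP]; see also [W] for graph parameters.

**Lemma 3.** *Suppose $\pi[(S^1\times S^3)\#(S^2\times S^2)]=0$. Then there are integers $d,e\ge1$ such that $F\langle x\mid x^m\rangle=m^d$ for all $m\geq1$ prime to $e$.*

*Proof.* **The category.** Take as objects the integers $a\ge0$. A morphism $a\to b$ is a linear combination of presentations with input generators $x_1,\dots,x_a$, output generators $y_1,\dots,y_b$, and any number of internal generators. Presentations are taken up to the moves above, with only internal generators added or deleted.

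Composition identifies outputs with inputs and makes them internal. The tensor product is the free product. The identity of the generating object is $\langle x,y\mid xy^{-1}\rangle$. The same presentation, with both generators regarded as inputs or both as outputs, makes that object self-dual. We obtain a rigid symmetric monoidal category.

Divide by the tensor ideal of morphisms $u$ with $F(\operatorname{tr}(vu))=0$ for all $v$, and adjoin direct sums and summands. Call the result $\mathcal C$. Multiplicativity of $F$ gives $\operatorname{End}(\mathbf 1)=\mathbb C$, and the trace pairing is nondegenerate. By (4), $\dim\operatorname{End}(M^{\otimes\ell})$ grows at most exponentially in $\ell$ for every object $M$.

**A fiber functor.** Nilpotent endomorphisms in $\mathcal C$ have trace zero. Otherwise, passing to a power, we find $u\in\operatorname{End}(M)$ with $\operatorname{tr}u\ne0$ and $\operatorname{tr}u^j=0$ for all $j\ge2$. The matrix $\operatorname{tr}(\tau^{-1}\sigma u^{\otimes\ell})$, indexed by $\sigma,\tau\in S_\ell$, is then diagonal of rank $\ell!$. This is impossible for large $\ell$.

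By nondegeneracy, every endomorphism algebra has zero radical. So $\mathcal C$ is semisimple abelian [J, Lemma 2]. Deligne's theorem [D] states that a finitely generated symmetric tensor category over $\mathbb C$, in which lengths of tensor powers grow at most exponentially, has a fiber functor to super vector spaces. Fix such a functor on $\mathcal C$.

**The Hopf algebra.** A homomorphism $\phi$ of free groups gives a morphism with relators $x_i\phi(x_i)^{-1}$. This assignment is a symmetric monoidal functor. The free group of rank one is a cogroup, so the generating object becomes a finite-dimensional supercommutative Hopf superalgebra $\mathcal H$.

By Kostant's structure theorem [Ko], $\mathcal H$ is the algebra of functions on $G\ltimes V$, where $G$ is a finite group and $V$ is a purely odd vector group. Put $d=\dim V$. Since
$$\operatorname{sdim}\mathcal H=F\langle x\mid1\rangle=\pi[(S^1\times S^3)\#(S^2\times S^2)]=0,$$
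we have $d\ge1$.

Let $\omega\in\mathcal H$ and $\lambda\in\mathcal H^*$ be the images of $\langle y\mid y\rangle$ and $\langle x\mid\ \rangle$. Then $\lambda(\omega)=F\langle z\mid z\rangle=1$. Multiplication by $\omega$ is represented by
$$\langle x,y\mid xy^{-1},y\rangle\sim\langle x,y\mid x,y\rangle,$$
which is the counit followed by $\omega$. So $\omega$ is killed by the augmentation ideal. It is therefore supported on the identity component, where it lies in $\Lambda^dV^*$.

The homomorphism $x\mapsto y^m$ acts on $\mathcal H$ by pullback $[m]^*$ along the $m$-th power map. If $m$ is prime to $e=|G|$, the preimage of the identity component is that component itself, on which the map is multiplication by $m$. Hence
$$F\langle x\mid x^m\rangle=\lambda([m]^*\omega)=m^d.\qquad∎$$

### 2.5. Conclusion

Suppose that some $\pi$ satisfies the hypothesis of Lemma 3. Fix $m$ prime to $e$, put $\delta=m^d$, and use the fillings $W_\sigma$ for $L=L_m$.

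Every link in $S^4$ is trivial. Hence $W_\sigma\cup\overline W_\tau$ is a connected sum of manifolds $(S^2\times D^2)\cup(L_m^\circ\times S^1)$, one for each cycle of $\tau^{-1}\sigma$. The two possible framings give the same summand: $L_m$ has an effective circle action with a fixed circle, so the Gluck twist extends over $L_m^\circ\times S^1$. Each summand is therefore
$$\partial(L_m^\circ\times D^2)=\partial N\langle x\mid x^m\rangle.$$
By Lemma 3,
$$\pi[W_\sigma\cup\overline W_\tau]=\delta^{\,\mathrm{cycles}(\tau^{-1}\sigma)}.$$

This is the Hilbert–Schmidt Gram matrix of the permutation operators on $(\mathbb C^\delta)^{\otimes\ell}$. Its rank is the dimension of their span, which is at least the size of any $S_\ell$-orbit of standard basis tensors. There are at most $(\ell+1)^\delta$ orbits. By (3) and Lemma 2,
$$\frac{\delta^\ell}{(\ell+1)^\delta}\le C_0^{\ell+1}\quad\text{for all }\ell.$$
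So $m^d\le C_0$ for every $m$ prime to $e$, a contradiction.

Thus no $\pi$ kills $[S^1\times S^3][S^2\times S^2]$, and both factors are invertible. Invertibility of the first makes $Z(S^3)$ semisimple. Lemma 1, applied to each Sawin summand, then makes $Z(S^1\times S^2)$ semisimple.

Finally, homeomorphic closed connected 4-manifolds $X,X'$ become diffeomorphic after summing with copies of $S^2\times S^2$ [Go]. Invertibility of $[S^2\times S^2]$ gives $[X]=[X']$. This proves Theorem A. ∎

## 3. Proof of Theorem C

Necessity holds because state spaces are finite-dimensional. Assume now that $f$ has finite rank.

**Gluing along trees.** We start with a version of the universal construction [BHMV]. For connected $Y$, let $V(Y)$ be the vector space spanned by fillings of $Y$, modulo the kernel of the pairing $f(X_1\cup_YX_2)$. It is finite-dimensional and dual to $V(\overline Y)$.

For connected $W$ with boundary components $Y_1,\dots,Y_r$, define $T_W\in\bigotimes V(Y_i)$ by
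$$T_W(M_1,\dots,M_r)=f(W\cup M_1\cup\dots\cup M_r),$$
where $M_i$ fills $\overline Y_i$. This descends to each $V(\overline Y_i)$, because capping the other components leaves a filling of $Y_i$. For $r=0$ it is the scalar $f(W)$. These tensors have three properties.

1. $T_{Y\times I}$ is the copairing, by definition.
2. Gluing two different connected manifolds along one boundary component corresponds to contracting their tensors. After all other components are capped, this is the definition of the pairing.
3. If $W'$ is obtained by gluing together two boundary components of one connected manifold, then $T_{W'}=0$. Indeed, every closure of $W'$ contains a nonseparating hypersurface, and so has $b_1>0$.

The only defect is that the self-contraction of $T_W$ need not vanish in case 3.

**Killing loops.** Choose a commutative Frobenius algebra or superalgebra $(A,\varepsilon)$ with $\varepsilon(1)=1$ and zero handle element.

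- In characteristic $p$, take $A=\Bbbk[\mathbb Z/p]$, with $\varepsilon$ the coefficient of the identity. The handle element is $\sum_g gg^{-1}=p=0$.
- In characteristic zero, take $A=\Lambda(\xi,\eta)$, with $\varepsilon(1)=\varepsilon(\xi\eta)=1$ and $\varepsilon(\xi)=\varepsilon(\eta)=0$. Every multiplication operator has supertrace zero, so the handle element vanishes.

The second algebra underlies the fermionic model of spanning forests [CJS+]; compare [KOK].

Let $a_r\in A^{\otimes r}$ be the even symmetric tensor that the associated two-dimensional theory assigns to a sphere with $r$ holes. Then $a_0=1$, and $a_2$ is the copairing. Contracting $a_r$ with $a_s$ along one leg gives $a_{r+s-2}$. Contracting two legs of a single $a_r$ gives zero.

For connected $Y$ and $W$, set
$$Z(Y)=V(Y)\otimes A,\qquad Z(W)=T_W\otimes a_r,$$
and extend to disjoint unions by tensor product. The pairing identifies $Z(\overline Y)$ with the dual of $Z(Y)$, so bordisms give linear maps. These maps are diffeomorphism invariant and compatible with permuting components, and cylinders give identities.

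Any gluing can be performed one boundary component at a time. If a step joins different connected pieces, both tensor factors obey the gluing law. If it joins a piece to itself, both sides of the gluing law vanish: one by property 3, and the other by self-contraction of $a_r$.

So $Z$ is a symmetric monoidal functor, and $Z(X)=f(X)$ for closed connected $X$. ∎

## 4. Proof of Theorem D

There are two difficulties. Floer homology is infinite-dimensional, and the positive part of $H^2(X)$ need not be carried by either side of a splitting. We do not assume the simple type conjecture.

### 4.1. Input from gauge theory

Let $X=X_1\cup_YX_2$, with $Y$ connected, $b_1(X)=0$ and $b^+(X)\ge2$. Puncturing the $X_i$ gives cobordisms $S^3\to Y\to S^3$. We fix homology orientations on these and use the composite orientation on $X$.

Write $SW_d(\mathfrak s)$ for the invariant evaluated on $U^d$. It vanishes unless $(c_1(\mathfrak s)^2-2\chi-3\sigma)/4=2d$, and $SW_0=SW$.

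Put $\Lambda=H^1(Y;\mathbb Z)$, and fix a bundle for each spin$^c$ structure $\mathfrak t$ on $Y$. A *relative* spin$^c$ structure on $X_i$ includes a homotopy class of identifications with one of these bundles over $Y$. The group $\Lambda$ acts by changing the identification. Spin$^c$ structures on $X$ are the diagonal orbits of matching pairs $(z_1,z_2)$.

For a character $\rho:\Lambda\to\mathbb C^\times$, *weights* are $\mathbb C^\times$-valued functions on relative spin$^c$ structures with
$$w_1(uz)=\rho(u)w_1(z),\qquad w_2(uz)=\rho(u)^{-1}w_2(z).$$
Their product $w$ is a function on spin$^c$ structures on $X$. In the language of [KM, §§22–23], $\rho$ is a local system and the $w_i$ are cobordism morphisms of local systems. Put
$$\mathfrak m(X;w)=\sum_{\mathfrak s} w(\mathfrak s)SW(\mathfrak s).$$

We use four facts from Kronheimer and Mrowka's book [KM].

**(F1) Floer complexes** (§§22, 33–35). There is a chain map $j:\check C\to\hat C$ of complexes of free $\mathbb C[\Lambda]$-modules associated to $Y$. It splits over $\mathfrak t$, with finitely many nonzero summands. For nontorsion $\mathfrak t$, the summands have finite rank and $j$ is an isomorphism. For torsion $\mathfrak t$, they are $\mathbb Z$-graded of finite rank in each degree, with $\check C$ bounded below and $\hat C$ bounded above.

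After specializing at $\rho$, the homology $\widehat{HM}(Y;\rho)$ is finitely generated over $\mathbb C[U]$, where $\deg U=-2$. If $\rho\ne1$, then $j_*$ is an isomorphism. Indeed, the cone of $j$ computes $\overline{HM}$, whose spectral sequence starts from the $\rho$-twisted homology of the torus of flat connections, and this is zero.

**(F2) Relative invariants** (§§3.4–3.5, 25, 27–28). The weighted filling $X_1$ gives a cycle
$$\psi(X_1)=\sum_{\mathfrak s_1}\psi(X_1,\mathfrak s_1)$$
in the degree completion of $\hat C_\rho$. The weighted filling $X_2$ gives a cocycle $\phi(X_2)$ on $\check C_\rho$. Each coefficient is a finite sum of values of $w_i$, with integer multiplicities independent of the weight.

If $\mathfrak s_1|_Y=\mathfrak t$ is torsion, then $\psi(X_1,\mathfrak s_1)$ is homogeneous of degree
$$\tfrac14\big(c_1(\mathfrak s_1)^2-2\chi(X_1)-3\sigma(X_1)\big)+\mathrm{const}(Y,\mathfrak t).$$
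If $b^+(X_1)\ge1$, the class of $\psi(X_1)$ lies in $\operatorname{im}j_*$.

**(F3) Composition law** (§§3.5–3.8, 27). If $b^+(X_2)\ge2$, the mixed map $\overrightarrow{HM}$ gives a functional $\vec\phi(X_2)$ on $\widehat{HM}(Y;\rho)$, vanishing in sufficiently low degrees, with
$$\vec\phi(X_2)\big(U^d\psi(X_1,\mathfrak s_1)\big)=\sum_{\mathfrak s|_{X_1}=\mathfrak s_1}w(\mathfrak s)SW_d(\mathfrak s).$$

**(F4) Twisted pairing formula** (§3.9). If $w(\mathfrak s)=\exp\langle c_1(\mathfrak s),h\rangle$ with $h\in H_2(X;\mathbb C)$, and $\rho\ne1$, then
$$\mathfrak m(X;w)=\phi(X_2)\big(j_*^{-1}\psi(X_1)\big).$$
The book states this for real $h$. Both sides are holomorphic on the connected set of complex $h$ where $\rho\ne1$, so the complex case follows. The factorization $w=w_1w_2$ is immaterial, since changing it rescales the $\mathfrak t$-components of $\psi$ and $\phi$ inversely.

We also use a case of a relation of Ozsváth and Szabó [OS, Theorem 1.6].

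**(F5)** Let $\Sigma\subset X$ be a connected embedded surface of genus $g\ge1$, and suppose that $2n:=\Sigma\cdot\Sigma-\langle c_1(\mathfrak s),\Sigma\rangle\ge0$. Then for $d\ge g$,
$$SW_d(\mathfrak s)=SW_{d+n}(\mathfrak s-PD[\Sigma]).$$

### 4.2. Finitely many types of filling

Fix $Y$, $N$ and $H$, and put $R=\mathbb Z/N$. Choose a framed link $\Gamma\subset Y$ whose components generate $H_1(Y;\mathbb Z)$. For a filling $X_i$, the group $D_i=H_2(X_i,\Gamma;R)$ has an intersection form, defined by pushing $\Gamma$ off along its framing.

Call a filling *relevant* if it occurs in a splitting of a member of $\mathcal X(H)$. Our invariant vanishes on any pair containing an irrelevant filling. For a relevant filling, Mayer–Vietoris shows that $H_1(Y;R)\to H_1(X_i;R)$ is onto. It also bounds $|D_i|$ and the Betti numbers of $X_i$ in terms of $Y,\Gamma,N,H$.

Define the *type* of a relevant filling to consist of:

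- its Betti numbers, signature and $b^+$;
- the kernel of $H_1(Y;R)\to H_1(X_i;R)$;
- the isomorphism class of $D_i$ with its form and the maps $H_2(Y,\Gamma;R)\to D_i\to H_1(\Gamma;R)$.

There are finitely many types.

Let $X=X_1\cup X_2$ with both fillings relevant. Then $H_1(X;R)=0$ exactly when the two kernels span $H_1(Y;R)$. In that case $b^+(X)=(\chi(X)+\sigma(X)-2)/2$, and $\chi$ and $\sigma$ are additive. Moreover,
$$H_2(X;R)=\frac{\ker\big(D_1\oplus D_2\to H_1(\Gamma;R)\big)}{\operatorname{im}H_2(Y,\Gamma;R)},$$
with the sum of the two forms. So the two types determine whether $X\in\mathcal X(H)$.

Fix a pair of types for which $X\in\mathcal X(H)$. It suffices to prove finite rank on this pair. We may assume that $b^+(X)$ is odd, hence at least three, since otherwise $SW=0$.

Identify each $D_i$ with a fixed model of its type. This gives isometries $H\cong H_2(X;R)$ under which each $h\in H$ is written as $\nu_1+\nu_2$. Here $\nu_i\in D_i$ depends only on $h$ and $X_i$, and $\partial\nu_1=-\partial\nu_2$ depends only on $h$.

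Trivialize the determinant line of each $\mathfrak t$ over $\Gamma$. A relative spin$^c$ structure $z$ then has a class $c_1(z)\in H^2(X_i,\Gamma;\mathbb Z)$. Put $\zeta=e^{2\pi i/N}$ and
$$w_i(z)=\zeta^{\langle c_1(z),\nu_i\rangle}.$$
With a suitable sign convention for the action of $\Lambda$, these are weights for $\rho(u)=\zeta^{2\langle u,\partial\nu_1\rangle}$. This character does not depend on the fillings. The product weight is $w(\mathfrak s)=\zeta^{\langle c_1(\mathfrak s),h\rangle}$.

As $h$ varies, the numbers $\mathfrak m(X;w)$ form the Fourier transform of $sw_X$. Finite-rank functions form an algebra, and a rational matrix has the same rank over $\mathbb Q$ and $\mathbb C$. Theorem D therefore follows from:

**Proposition 4.** *For each $h\in H$, the function $\mathfrak m(X_1\cup X_2;w)$ has finite rank on the fixed pair of types.*

Put
$$r=b_1(Y)-b_1(X_1)-b_1(X_2).$$
This is the rank of the Mayer–Vietoris map $H_2(X)\to H_1(Y)$, and it is determined by the types.

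### 4.3. The case $r=0$

Here $H_2(X_1)\oplus H_2(X_2)\to H_2(X)$ is rationally onto, so $b^+(X)=b^+(X_1)+b^+(X_2)$. Exchanging the sides if necessary, assume $b^+(X_2)\ge2$. By (F3),
$$\mathfrak m(X;w)=\vec\phi(X_2)(\psi(X_1)).$$

If $b^+(X_1)\ge1$, then $\psi(X_1)$ lies in $\operatorname{im}j_*$. This space is finite-dimensional by (F1), and we are done.

Suppose $b^+(X_1)=0$. The nontorsion summands are finite-dimensional, so fix a torsion $\mathfrak t$ and put $M=\widehat{HM}(Y,\mathfrak t;\rho)$. Let $M_0$ be the span of the homogeneous elements $y$ such that $\vec\phi(X_2)(U^dy)=0$ for all $d\geq0$ and all $X_2$ of the fixed type. Our functionals factor through $\overline M=M/M_0$.

The $U$-torsion submodule $T\subset\overline M$ is finite-dimensional, because $M$ is finitely generated. It therefore suffices to show that the $\mathfrak t$-components of the classes $\psi(X_1)$ span a finite-dimensional subspace of the completion of $\overline M/T$.

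Fix $X_1$ over which $\mathfrak t$ extends. Let $\Omega$ be $H_2(X_1;\mathbb Z)$ modulo the radical of its intersection form. It is a negative definite lattice. The extensions of $\mathfrak t$ form a torsor under
$$E=\operatorname{im}\big(PD:H_2(X_1;\mathbb Z)\to H^2(X_1;\mathbb Z)\big),$$
and $E/\mathrm{Tors}\,E=\Omega$.

Choose an extension $\mathfrak s_0$ with $c_1^2$ maximal. For $e\in H_2(X_1;\mathbb Z)$ put
$$\mathfrak s_e=\mathfrak s_0+PD(e),\qquad \kappa(e)=\zeta^{2e\cdot\nu_1},\qquad n(e)=-\tfrac12\big(\langle c_1(\mathfrak s_0),e\rangle+e\cdot e\big).$$
The integer $n(e)=(c_1(\mathfrak s_0)^2-c_1(\mathfrak s_e)^2)/8$ is nonnegative and depends only on the image of $e$ in $\Omega$. We claim that
$$\psi(X_1,\mathfrak s_e)=\kappa(e)\,U^{n(e)}\psi(X_1,\mathfrak s_0)\quad\text{in }\overline M/T.\tag{5}$$

Represent $e$ by a connected surface in $X_1$ of genus $g\ge1$. For any $X_2$, any $\mathfrak s$ extending $\mathfrak s_e$, and any $d\ge g$, (F5) gives
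$$SW_d(\mathfrak s)=SW_{d+n(e)}(\mathfrak s-PD(e)).$$
Also $w(\mathfrak s)=\kappa(e)w(\mathfrak s-PD(e))$. The two sides of (5) have the same degree by (F2). Summing over $\mathfrak s$ and using (F3), we find that $U^g$ times their difference lies in $M_0$. This proves (5).

Now sum (5) over all extensions of $\mathfrak t$. If $\kappa$ is nontrivial on the radical, the sum over each fiber of $E\to\Omega$ vanishes. Otherwise the total is
$$|\mathrm{Tors}\,E|\cdot\theta(U)\,\psi(X_1,\mathfrak s_0),\qquad\theta(U)=\sum_{e\in\Omega}\kappa(e)U^{n(e)}.$$

Only finitely many triples $(\Omega,c_1(\mathfrak s_0),\kappa)$ occur up to isomorphism, for the following reasons.

- The rank of $\Omega$ is fixed, and $\Omega^*/\Omega$ is a subquotient of $\mathrm{Tors}\,H_1(Y;\mathbb Z)$. There are finitely many definite lattices of bounded rank and determinant.
- The vector $c_1(\mathfrak s_0)\in\Omega^*$ is shortest in its coset modulo $2\Omega$.
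- The character $\kappa$ has order dividing $N$.

So there are finitely many series $\theta$ and, by (F2), finitely many possible degrees for $\psi(X_1,\mathfrak s_0)$. Each graded piece of $M$ is finite-dimensional. This proves the case $r=0$.

### 4.4. The case $r>0$

Here we deform the weight so that (F4) applies, and take a limit. The available directions of deformation depend on both fillings. The next lemma shows that the limit nevertheless has finite rank.

**Lemma 5.** *Let $S=\mathbb C[[x_1,\dots,x_b]]$. Let $j:C\to C'$ be a chain map of $\mathbb Z$-graded complexes of finite free $S$-modules that becomes a homotopy equivalence over each $S[1/x_i]$. Let $k_1+k_2<b$. Suppose we are given:*

- *for each $\alpha$ in a set $I_1$, an ideal $J_\alpha$ generated by $k_1$ independent linear forms, and a degree-zero cycle $\psi_\alpha$ of $C'/J_\alpha C'$;*
- *for each $\beta$ in a set $I_2$, an ideal $J_\beta$ generated by $k_2$ independent linear forms, and a chain map $\phi_\beta:C\to S/J_\beta$, with target in degree zero.*

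*Then there is a finite-rank function $\gamma$ on $I_1\times I_2$ with the following property. Whenever $v\ne0$ is a common zero of the forms for $\alpha$ and $\beta$, the Laurent series $\phi_\beta(j_*^{-1}\psi_\alpha)\in\mathbb C((\tau))$ obtained by substituting $x=\tau v$ has constant term $\gamma(\alpha,\beta)$.*

*Proof.* The Koszul complexes $K_\alpha$ and $K_\beta$ are finite free resolutions of $S/J_\alpha$ and $S/J_\beta$. Lift $\psi_\alpha$ to a cycle in $C'\otimes K_\alpha$, and lift $\phi_\beta$ to a chain map $C\to K_\beta$.

Let $\mathcal A$ be the ring of finite-rank functions on $I_1\times I_2$. In fixed bases, every power series coefficient of these lifts and of the Koszul differentials depends on only one of $\alpha,\beta$. They therefore define, over $\mathcal A[[x]]$, Koszul complexes $K_1,K_2$, a cycle $\Psi\in C'\otimes K_1$, and a chain map $\Phi:C\to K_2$.

Let $\mathcal E$ be the Čech complex with
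$$\mathcal E_{-p}=\bigoplus_{i_0<\dots<i_p}\mathcal A[[x]]\big[(x_{i_0}\cdots x_{i_p})^{-1}\big],\qquad 0\le p<b.$$
The complexes $K_1$ and $\mathcal E$ are bounded, so $j$ becomes a quasi-isomorphism after tensoring with $K_1\otimes\mathcal E$. Choose a cycle $\Theta\in C\otimes K_1\otimes\mathcal E$ with $j\Theta$ homologous to $\Psi\otimes1$. Then
$$c=\Phi(\Theta)\in K_2\otimes K_1\otimes\mathcal E$$
is a cycle of degree zero.

Give the $x_i$ and the Koszul generators homogeneity one. The homogeneity-zero part of $K_2\otimes K_1\otimes\mathcal E$ is the Čech complex of a complex of sheaves on $\mathbb P^{b-1}_{\mathcal A}$. Its terms are one copy of $\mathcal O$ and sums of copies of $\mathcal O(-q)$, for $1\le q\le k_1+k_2<b$. These $\mathcal O(-q)$ have no cohomology, and $\mathcal O$ has only $H^0=\mathcal A$. So the homogeneity-zero part of $c$ is homologous to a constant $\gamma\in\mathcal A$.

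Given $\alpha,\beta,v$, choose $i$ with $v_i\ne0$. Evaluate coefficients at $(\alpha,\beta)$, project $\mathcal E$ onto its $i$-th chart, send the Koszul generators to zero, and put $x=\tau v$. This is a chain map to $\mathbb C((\tau))$, because the linear forms vanish at $v$. It sends $c$ to $\phi_\beta(j_*^{-1}\psi_\alpha)$, and sends the homogeneity-zero part of $c$ to the constant term. That term is therefore $\gamma(\alpha,\beta)$. ∎

To apply the lemma, put $b=b_1(Y)$ and $k_i=b_1(X_i)$. The subspace
$$L_i=\ker\big(H_1(Y;\mathbb C)\to H_1(X_i;\mathbb C)\big)$$
has codimension $k_i$, and $k_1+k_2=b-r<b$.

Fix a linear section $\eta:H_1(Y;\mathbb C)\to H_1(\Gamma;\mathbb C)$. For each filling, choose a linear map $\mu_i:L_i\to H_2(X_i,\Gamma;\mathbb C)$, with $\partial\mu_1=\eta$ and $\partial\mu_2=-\eta$. For $x\in L_i$ put
$$w_i^x(z)=w_i(z)\exp\langle c_1(z),\mu_i(x)\rangle.$$
These are weights for $\rho_x(u)=\rho(u)e^{2\langle u,x\rangle}$.

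Let $S$ be the ring of formal functions on $H_1(Y;\mathbb C)$ at zero. The map $u\mapsto\rho_x(u)$ identifies $S$ with the completion of $\mathbb C[\Lambda]$ at $\rho$.

Fix a torsion $\mathfrak t$. By (F1), the cone of $j$ is acyclic modulo the maximal ideal of every nontrivial character. It is therefore acyclic after localizing at any such ideal, so its homology is supported at the trivial character. By flatness, the cone is acyclic over each $S[1/x_i]$. These rings have finite global dimension, so the cone is contractible there.

By (F2), Taylor expansion in $x\in L_i$ turns $\psi(X_1)$ and $\phi(X_2)$ into the data required by Lemma 5, one degree at a time.

For a given pair of fillings, choose $0\ne v\in L_1\cap L_2$. For small $\tau\ne0$ we have $\rho_{\tau v}\ne1$. Since $H_1(X;R)=0$, the class $h$ lifts to an integral class, so the weight $w^{\tau v}$ has the form required in (F4). Thus
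$$\mathfrak m(X;w^{\tau v})=\phi(X_2)\big(j_*^{-1}\psi(X_1)\big)\Big|_{x=\tau v}.$$

The left side is holomorphic in $\tau$, with constant term $\mathfrak m(X;w)$. The right side is a finite sum whose index set depends only on $Y$.

- Each nontorsion $\mathfrak t$ contributes a term holomorphic at zero. Its value there is a bilinear pairing on fixed finite-dimensional spaces.
- Each torsion $\mathfrak t$ contributes one term for each of the finitely many degrees in which both $\check C$ and $\hat C$ are nonzero. Its constant term has finite rank by Lemma 5.

This proves Proposition 4, and hence Theorem D. ∎

## 5. Proof of Theorem B

Let $f$ be an integer invariant from Theorem D. It vanishes when $b_1>0$. For $q\ge2$, define $f_q(X)\in\Bbbk$ to be $1$ if $f(X)\equiv1\pmod q$, and $0$ otherwise.

For each $Y$, the rows of the matrix $f(X_1\cup_YX_2)$ generate a finitely generated abelian group. Indeed, finite rank means that restriction to suitable finitely many columns is injective on their span. So there are only finitely many distinct rows modulo $q$, and $f_q$ has finite rank over every field.

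By Theorem C, each $f_q$ is the partition function of a theory over $\Bbbk$. In characteristic zero, so is $f$ itself.

**Parts 1 and 2.** Take $N=2$, let $H$ be the K3 lattice modulo 2, and put $P(y)=(\sum_a y_a)^2$. For a suitable homology orientation, $E(2)_m$ has exactly $m$ basic classes. Each has a zero-dimensional moduli space and invariant $1$ [FS; GS, §3.3]. Thus $f(E(2)_m)=m^2$ for odd $m$. The invariant $f$ proves part 2, and $f_3$ proves part 1.

**Part 3.** For any $N\geq2$, take $H=H_2(X;\mathbb Z/N)$ and
$$P(y)=1+\prod_{g\in\mathcal G}\|y-g\cdot sw_X\|^2.$$
Then $f(X)=1$. Since every $f_q$ agrees on $X$ and $X'$, we also have $f(X')=1$. Hence there is an isometry modulo $N$ carrying $sw_X$ to $\pm sw_{X'}$.

Take $N=t!$ with $t$ large. Reduction modulo $N$ is injective on the finite supports of $SW_X$ and $SW_{X'}$. The isometry therefore induces a bijection $c_i\mapsto c_i'$ between the supports that preserves values up to one overall sign. Some bijection and sign occur for infinitely many $t$.

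For that bijection, $c_i\cdot c_j=c_i'\cdot c_j'$. Moreover, for all integers $a_i$ and $q\geq1$, the class $\sum a_ic_i$ is divisible by $q$ if and only if $\sum a_ic_i'$ is. In particular, one vanishes if and only if the other does.

The bijection thus extends to an isometry of the rational spans that identifies their integral points. This is the required isometry $B(X)\to B(X')$. ∎
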